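\documentclass[a4paper,reqno,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\tnorm}[1]{|\!|\!|#1|\!|\!|}
\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\H{{\mathcal{H}}}
\def\X{{\mathcal{X}}}
\def\K{{\mathcal{K}}}
\def\G{{\mathcal{G}}}
\def\bi{{\mathbf{i}}}
\def\bj{{\mathbf{j}}}
\def\bl{{\mathbf{l}}}
\def\one{{\mathbf{1}}}
\def\<{{\langle}}
\def\>{{\rangle}}
\def\ep{{\varepsilon}}

\title{Dispersive estimates for Schr\"odinger equations with many inverse-square singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
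We prove the global $L^1$--$L^\infty$ dispersive estimate for the operator $-\Delta+\sum_jc_j|x-a_j|^{-2}$, $c_j\ge0$, in all dimensions $n\ge3$. The poles $a_j$ may be infinite in number and placed arbitrarily, and the constant depends only on $n$ and $\sum_jc_j$. More generally, we consider a class of large sign-changing potentials with $-\Delta+V\ge-\delta\Delta$ which is invariant under translations and scaling. In this class the dispersive estimate holds if and only if the heat semigroup decays at the free rate. We also obtain $L^{q'}$--$L^q$ estimates for attractive poles and dispersive estimates for the wave equation. The main step is to show that the outgoing resolvent, divided by the free phase, is H\"older continuous in the energy with the free spatial decay.
\end{abstract}

\section{Introduction}
We study the time decay of solutions to
$$
i\partial_tu(t,x)=Hu(t,x);\quad u(0,x)=\psi(x),
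$$
where $H=-\Delta+V(x)$ acts on $\R^n$, $n\ge3$, and the real potential $V$ has critical singularities at many points. The model case is the multipolar potential
\begin{align}
\label{multipolar}
V(x)=\sum_j\frac{c_j}{|x-a_j|^2}.
\end{align}

When $V=0$, the explicit kernel of the propagator gives the dispersive estimates
\begin{align}
\tag{D$_q$}
\norm{e^{-itH}}_{L^{q'}\to L^q}\le C|t|^{-n(\frac12-\frac1q)},\quad t\neq0,
\end{align}
for $2\le q\le\infty$. The strongest of them is (D$_\infty$). It implies the Strichartz estimates \cite{KeTa} and, through their endpoint, global smoothing estimates of Kato--Yajima type. The free heat semigroup obeys the parallel bounds
\begin{align}
\tag{H$_q$}
\norm{e^{-tH}}_{L^{q'}\to L^q}\le Ct^{-n(\frac12-\frac1q)},\quad t>0.
\end{align}
These are much more stable. For instance, they hold for every $V\ge0$.

For potentials with enough decay and regularity, (D$_\infty$) was proved in \cite{JSS,Yaj,RoSc,BeGo}. In dimension three, \cite{BeGo} reaches a global Kato class, which $|x|^{-2}$ misses by a logarithm. Inverse-square size is a threshold: Strichartz estimates can fail for potentials with slower decay \cite{GVV} or with a slightly stronger singularity \cite{Duy2}. Strichartz and smoothing estimates at this threshold were obtained by Burq, Planchon, Stalker and Tahvildar-Zadeh \cite{BPST}, Bouclet and Mizutani \cite{BoMi} and Mizutani \cite{Miz1}, under a virial condition. Fixed-time estimates are known for the exactly solvable model. For $0\le c<(n-2)^2/4$, set
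$$
\sigma(c)=\frac{n-2}2-\Big(\frac{(n-2)^2}{4}-c\Big)^{1/2}.
$$

\begin{theorem}[\cite{FFFP,MSZ,Tai}]
\label{theorem_known}
If $c\ge0$, then $-\Delta+c|x|^{-2}$ satisfies {\rm(D$_\infty$)}. If $0<c<(n-2)^2/4$, then $-\Delta-c|x|^{-2}$ satisfies {\rm(D$_q$)} for $2\le q<n/\sigma(c)$.
\end{theorem}

The first statement is due to Fanelli, Felli, Fontelos and Primo for $n=3$ and to Taira for all $n$. The second is due to Miao, Su and Zheng. For homogeneous potentials with angular dependence, Jia and Zhang \cite{JiZh} proved (D$_\infty$) after a localization away from antipodal points. All these proofs separate variables.

With two or more poles there is no separation of variables, and a wave can be diffracted back and forth between the poles indefinitely. The virial condition of \cite{Miz1} fails too, because $x\cdot\nabla V$ has a cubic singularity at each pole other than the origin. For finitely many poles, Duyckaerts \cite{Duy1} proved high energy resolvent estimates and local-in-time smoothing. Strichartz estimates for a related model with several Aharonov--Bohm poles appear in \cite{YaZh}. To our knowledge, (D$_\infty$) has not been established for \eqref{multipolar} even with two poles. We prove it for any number of poles, uniformly in their positions.

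We fix the integer $m_0=50n^2$, which we have not tried to minimize, and work under the following condition.

\begin{assumption}
\label{assumption_A}
There are a Borel measure $\mu\ge0$ with $\mu(\R^n)\le M<\infty$ and real functions $V_R\in C^{m_0}(\R^n)$, $R\in2^{\Z}$, such that $V=\sum_RV_R$ and
\begin{align}
\label{atoms}
|\partial^\alpha V_R(x)|\le R^{-2-|\alpha|}\mu(B(x,R)),\quad|\alpha|\le m_0.
\end{align}
Moreover, for some $\delta>0$,
\begin{align}
\label{positive}
\<(-\Delta+V)u,u\>\ge\delta\norm{\nabla u}_{L^2}^2,\quad u\in C_0^\infty(\R^n).
\end{align}
\end{assumption}

Summing \eqref{atoms} over $R$ gives
\begin{align}
\label{size}
|V(x)|\le2\int|x-a|^{-2}\,d\mu(a).
\end{align}
Thus $\norm{V}_{L^{n/2,\infty}}\le CM$. By Hardy's inequality and \eqref{positive}, the form of $-\Delta+V$ is closed on the Sobolev space $\H^1$, and $H$ denotes the associated self-adjoint operator. Translations and the scalings $V\mapsto\lambda^2V(\lambda\,\cdot)$ preserve Assumption \ref{assumption_A} with the same $M$ and $\delta$.

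A dyadic partition of unity around each pole shows that \eqref{atoms} holds, with $\mu=C\sum_jc_j\delta_{a_j}$, whenever
$$
V(x)=\sum_jW_j(x-a_j),\qquad|\partial^\alpha W_j(x)|\le c_j|x|^{-2-|\alpha|}\ \ (|\alpha|\le m_0),\qquad\sum_jc_j<\infty.
$$
The $W_j$ need not be radial or homogeneous, so dipoles and screened Coulomb singularities are allowed. The set of poles may be dense in $\R^n$. In the same way, \eqref{atoms} holds for $V=\nu*|x|^{-2}$ with any finite signed measure $\nu$. Some regularity assumption is necessary for (D$_\infty$) when $n\ge4$ \cite{GoVi}.

Our main result is the following.

\begin{theorem}
\label{theorem_1}
Let $n\ge3$ and let $V$ satisfy Assumption \ref{assumption_A}.
\begin{itemize}
\item[{\rm(1)}] {\rm(D$_\infty$)} holds if and only if {\rm(H$_\infty$)} holds. In particular, it holds if $V\ge0$.
\item[{\rm(2)}] If {\rm(H$_{q_0}$)} holds for some $2<q_0\le\infty$, then {\rm(D$_q$)} holds for $2\le q<q_0$. Conversely, {\rm(D$_q$)} implies {\rm(H$_q$)}.
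\item[{\rm(3)}] If {\rm(H$_q$)} holds for some $2\le q\le\infty$ and $\varphi\in C_0^\infty((1/2,2))$, then
$$
\norm{e^{-it\sqrt H}\varphi(\sqrt H/\lambda)}_{L^{q'}\to L^q}\le C\big(\lambda^n\<\lambda t\>^{-\frac{n-1}2}\big)^{1-\frac2q},\quad t\in\R,\ \lambda>0.
$$
\end{itemize}
The constants depend on $V$ only through $M$, $\delta$ and the constant in the estimate assumed.
\end{theorem}

For superpositions of inverse-square potentials this takes an explicit form.

\begin{theorem}
\label{theorem_2}
Let $V=\nu*|x|^{-2}$, where $\nu$ is a finite signed measure whose negative part has mass $c<(n-2)^2/4$. If $c=0$, then {\rm(D$_q$)} holds for $2\le q\le\infty$. If $c>0$, it holds for $2\le q<n/\sigma(c)$, and this range is optimal for $\nu=-c\delta_0$. The constant depends only on $n$, $q$, $c$ and the total variation of $\nu$.
\end{theorem}

Both theorems follow from a description of the resolvent. We set
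$$
\gamma=\frac{n-1}2,\quad I=[1/2,2],\quad\X=L^{\frac{2n}{n-2},2}(\R^n),\quad\X'=L^{\frac{2n}{n+2},2}(\R^n).
$$
For $\bi\in\Z^n$, let $\one_\bi$ be the indicator function of the cube $\square_\bi=\bi+[0,1)^n$. For a function $m(k)$ on $I$ with values in a Banach space and for $L\ge1$, we define, in terms of H\"older norms,
$$
\norm{m}_{(L)}=L^\gamma\norm{m}_{C^{3/4}(I)}+\norm{m}_{C^{\gamma+3/4}(I)}.
$$

\begin{theorem}
\label{theorem_3}
Under Assumption \ref{assumption_A}, the boundary value $G(k)=(H-k^2-i0)^{-1}$, $k\in I$, exists as a weak limit of operators from $\X'$ to $\X$. As functions with values in $\mathbb B(\X',\X)$, its blocks satisfy
$$
\big\|e^{-ik|\bi-\bj|}\one_\bi G(k)\one_\bj\big\|_{(\<\bi-\bj\>)}\le C(n,M,\delta),\quad\bi,\bj\in\Z^n.
$$
\end{theorem}

By scaling, this covers all positive energies. A wave diffracted on its way from $\bj$ to $\bi$ arrives later than the direct wave, and the H\"older norms measure how its amplitude decreases with the delay.

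To prove Theorem \ref{theorem_3}, we split $V$ at a fixed multiple of the wavelength. For the part living on larger scales we show that the Born series converges in the above norm, wherever the poles are. In the remaining part only boundedly many unit cubes carry a large piece of the potential. We treat these by inverting a finite matrix, as one does for point interactions \cite{DPT}; this step is also in the spirit of the Wiener lemma of \cite{BeGo}. The invertibility comes from a compactness argument, so our constants are not explicit. We do not consider operators with negative eigenvalues.

\medskip
\noindent{\it Notation}. We write $\<x\>=(1+|x|^2)^{1/2}$, $2^*=2n/(n-2)$ and $2_*=2n/(n+2)$. We use the Sobolev and H\"older inequalities in Lorentz spaces,
$$
\norm{u}_\X\lesssim\norm{\nabla u}_{L^2},\qquad\norm{Wu}_{\X'}\lesssim\norm{W}_{L^{n/2,\infty}}\norm{u}_\X,
$$
and the fact that convolution with $|x|^{2-n}$ maps $\X'$ to $\X$. The free resolvent $G_0(k)=(-\Delta-k^2)^{-1}$, $\operatorname{Im}k>0$, is extended to $k>0$ by its boundary value. Its kernel is $e^{ikr}A(k,r)$ with $r=|x-y|$, where, for $k$ near $I$ with $\operatorname{Im}k\ge0$,
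\begin{align}
\label{free}
|\partial_k^j(r\partial_r)^lA(k,r)|\le C_{jl}\,g(r),\qquad g(r):=r^{2-n}+r^{-\gamma}.
\end{align}
Note that $\<r\>^\gamma g(r)\sim1+r^{2-n}$.

\medskip
Section \ref{section_uniform} gives a uniform bound for the resolvent. Section \ref{section_Born} contains the multilinear estimates for the Born series, and Section \ref{section_abstract} two abstract lemmas on matrices of operators. The theorems are proved in Section \ref{section_proof}.

\section{A uniform resolvent estimate}
\label{section_uniform}
In this section we assume only that $V$ is real and satisfies \eqref{positive} and \eqref{size}.

\begin{proposition}
\label{proposition_uniform}
There are $C,\ep_0>0$, depending only on $n,M,\delta$, such that $\norm{(H-k^2)^{-1}}_{\X'\to\X}\le C$ whenever $0<\arg k\le\ep_0$.
\end{proposition}

We follow the Agmon--Kato scheme in the form of \cite{IoSc,KoTa}, with changes needed because $V$ is not relatively compact. Let $p=2(n+1)/(n+3)$, so that $1/p-1/p'=2/(n+1)$. We use four known results.

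\begin{itemize}
\item[(F1)] (\cite{KRS,Gut}; see \cite[Proposition 1.1]{Miz2}.) The operator $G_0(k)$ maps $\X'$ to $\X\cap L^{p'}$, uniformly for $k$ near $1$ with $\operatorname{Im}k\ge0$.

\item[(F2)] (\cite[Theorems 1.1 and 1.2]{IoSc}.) Let $f\in L^p$, let $\hat f$ vanish on the unit sphere and let $v=G_0(1)f$. If $e^{\phi}=(1+|x|^2)^N(1+\ep|x|^2)^{-N}$ with $N\ge0$ and $0<\ep\le1$, then
$$
\norm{e^\phi v}_{L^{p'}}\le C_N\norm{e^\phi(\Delta+1)v}_{L^p}.
$$
The hypothesis in \cite{IoSc} is that $R^{-1}\int_{R\le|x|\le2R}|v|^2\to0$. This limit is a constant multiple of $\norm{\hat f}^2_{L^2(S^{n-1})}$ for Schwartz $f$, and hence for $f\in L^p$ by density.

\item[(F3)] (\cite[Proposition 4]{KoTa}.) For large $\tau$ and small $\ep>0$ there is a function $h=h_{\tau,\ep}$ on $[1,\infty)$ such that
$$
\norm{e^{h(|x|)}v}_{L^{p'}}\le C\norm{e^{h(|x|)}(\Delta+1)v}_{L^p}
$$
for all Schwartz $v$ supported in $|x|>1$, with $C$ independent of $\tau$ and $\ep$. It satisfies $0\le h'(r)\le2\tau r^{-1/2}$ and $h(r)=O(\log r)$ at infinity, and $h'(r)\to\tau r^{-1/2}$ as $\ep\to0$.

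\item[(F4)] (\cite{Ste}.) There is $\eta_n>0$ with the following property. Let $\Omega$ be open and connected, and let $\limsup_{r\to0}\norm{W}_{L^{n/2,\infty}(B(x,r))}\le\eta_n$ for all $x\in\Omega$. If $u\in W^{2,2_*}_{\mathrm{loc}}(\Omega)$ satisfies $|\Delta u|\le|Wu|$ and vanishes on a nonempty open set, then $u=0$.
\end{itemize}
We also note that \eqref{positive} gives, for $u\in\H^1_{\mathrm{loc}}$ and real $\chi\in C_0^\infty$,
\begin{align}
\label{Caccioppoli}
\delta\norm{\nabla(\chi u)}_{L^2}^2\le\operatorname{Re}\<(-\Delta+V)u,\chi^2u\>+\norm{u\nabla\chi}_{L^2}^2.
\end{align}

\begin{lemma}
\label{lemma_absence}
If $u\in\X\cap\H^1_{\mathrm{loc}}$ and $u=-G_0(1)Vu$, then $u=0$.
\end{lemma}

\begin{proof}
Let $f=-Vu\in\X'$. By (F1), $u\in L^{p'}$. The number $\<G_0(1)f,f\>=-\int V|u|^2$ is real, so the Stein--Tomas restriction of $\hat f$ to the unit sphere vanishes.

{\it Step 1: regularization}. Fix $K\ge1$. For a real function $\phi$ with Lipschitz constant at most $K$ and $\phi(0)=0$, set
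$$
E(\phi)=\big\|\big(e^{\phi(\bi)}\norm{u}_{L^2(\square_\bi)}\big)_{\bi}\big\|_{\ell^{p'}}.
$$
Let $v=\rho_\theta*u$, where $\rho_\theta$ is a standard mollifier of width $\theta<1$. We claim that, for a suitable $\theta=\theta(K)$ and every $\eta>0$,
\begin{align}
\label{absorb}
E(\phi)\le C_K\norm{e^\phi v}_{L^{p'}},\qquad\norm{e^\phi(\Delta+1)v}_{L^p}\le\eta E(\phi)+C_{K,\eta}
\end{align}
whenever $E(\phi)<\infty$, with constants independent of $\phi$.

By \eqref{Caccioppoli}, $\norm{u}_{\H^1(\square_\bi)}$ is controlled by the $L^2$ norm of $u$ on $\square_\bi$ and its neighbours. Hence $E(\phi)\le C_K\norm{e^\phi v}_{L^{p'}}+C_K\theta E(\phi)$, and we fix $\theta$ so that the last term is absorbed. Next, $(\Delta+1)v=\rho_\theta*(Vu)$ and
$$
\norm{Vu}_{L^1(\square_\bi)}\lesssim\norm{V}_{L^{2_*}(\square_\bi)}\norm{u}_{\H^1(\square_\bi)}.
$$
Since $V\in L^{n/2,\infty}\subset L^{2_*}+L^{(n+1)/2}$, the sequence $\norm{V}_{L^{2_*}(\square_\bi)}$ belongs to $\ell^{(n+1)/2}$. H\"older's inequality outside a large finite set of cubes gives the second bound in \eqref{absorb}.

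{\it Step 2: decay}. We apply (F2) to $v=G_0(1)(\rho_\theta*f)$, use \eqref{absorb} and let $\ep\to0$. It follows that $\norm{u}_{L^2(\square_\bi)}$ decays faster than any power of $|\bi|$. In particular, $v$ is a Schwartz function.

Now let $\omega$ be a unit vector, $L$ large and $\tau=K\sqrt L/4$. With $h=h_{\tau,\ep}$, set
$$
\phi(x)=h\big(\max(|x+L\omega|,L/4)\big)-h(L).
$$
This weight is admissible in Step 1, $E(\phi)<\infty$, and $\phi\le0$ on $B(-L\omega,L/2)$. Multiply $v$ by a cutoff which vanishes on $B(-L\omega,L/4)$ and equals $1$ outside $B(-L\omega,L/2)$. Then (F3), centred at $-L\omega$, gives
$$
\norm{e^\phi v}_{L^{p'}}\le C\norm{e^\phi(\Delta+1)v}_{L^p}+C_K.
$$
By \eqref{absorb}, $E(\phi)$ is bounded uniformly in $\ep$ and $L$. As $\ep\to0$ and then $L\to\infty$, $\phi(x)$ tends to $K\omega\cdot x/4$. Since $K$ and $\omega$ are arbitrary, Fatou's lemma and \eqref{Caccioppoli} show that $e^{\tau x_1}u\in\H^1$ for every $\tau$.

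{\it Step 3: vanishing on a half-space}. For $\tau\ge1$, the operator $e^{\tau x_1}(-\Delta-1)e^{-\tau x_1}$ has symbol $s_\tau(\xi)=|\xi|^2+2i\tau\xi_1-\tau^2-1$. As in \cite{HaTa}, let $\tnorm{w}=\norm{|s_\tau|^{1/2}\hat w}_{L^2}$. For $a\in\R^n$ and $R\ge1/\tau$,
\begin{align}
\label{HT}
\norm{w}_{L^2(B(a,R))}\lesssim(R/\tau)^{1/2}\tnorm{w},\qquad\norm{|x-a|^{-1}w}_{L^2}\lesssim\tnorm{w}.
\end{align}
Indeed, $s_\tau$ vanishes simply on a sphere of codimension two, so the mean of $1/|s_\tau|$ over any ball of radius $1/R$ is $O(R/\tau)$. Localizing $w$ amounts to convolving $\hat w$ with a bump on such a ball, and Cauchy--Schwarz gives the first bound. The second follows by dyadic summation on $|x-a|\ge1/\tau$. On $|x-a|\le1/\tau$ we use Hardy's inequality for the frequencies $|\xi|\ge4\tau$, and the bound $\int_{|\xi|\le4\tau}|\hat w|\lesssim\tau^{(n-2)/2}\tnorm{w}$ for the others.

By \eqref{size} and \eqref{HT},
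$$
\int_{|x|\ge L}|V||w|^2\,dx\le C\big(\mu(\{|a|\ge L/2\})+M/L\big)\tnorm{w}^2\le\tfrac12\tnorm{w}^2
$$
for a large $L$ independent of $\tau$. Take $\chi\in C_0^\infty(B(0,2L))$ equal to $1$ on $B(0,L)$ and let $w=e^{\tau x_1}(1-\chi)u$. Then $s_\tau(D)w=-Vw+e^{\tau x_1}[\Delta,\chi]u$. Pairing this with $(s_\tau/|s_\tau|)(D)w$, which has the same norm as $w$, we get $\norm{|x|^{-1}w}_{L^2}\lesssim\tnorm{w}\le Ce^{2L\tau}$. Letting $\tau\to\infty$ shows that $u=0$ for $x_1>2L$.

{\it Step 4: unique continuation}. For small $r$, \eqref{size} gives
$$
\norm{V}_{L^{n/2,\infty}(B(x,r))}\lesssim\mu(B(x,\sqrt r))+Mr.
$$
Let $\Omega$ be the complement of the finitely many atoms of $\mu$ whose mass exceeds a small dimensional constant. Then $\Omega$ is connected, and $W=V-1$ satisfies the condition in (F4).

It remains to check the regularity of $u$. Fix $b$ slightly larger than $2^*$. If $B$ is a small ball around a point of $\Omega$, then $(-\Delta)^{-1}V\one_B$ is a contraction on both $L^{2^*}$ and $L^b$. For $\chi\in C_0^\infty(B)$, the function $(-\Delta+V)(\chi u)$ is in $L^2$ with compact support, so $\chi u\in L^b$. Hence $\Delta u\in L^{2_*}_{\mathrm{loc}}(\Omega)$, and (F4) gives $u=0$.
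\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition_uniform}]
Suppose that the assertion fails. By scaling, there are potentials $V_j$ with measures $\mu_j$ and common constants $M,\delta$, numbers $k_j\to1$ with $\operatorname{Im}k_j>0$, and $u_j\in\H^1$ such that
$$
\norm{u_j}_\X=1,\qquad f_j:=(-\Delta+V_j-k_j^2)u_j\to0\ \text{ in }\X'.
$$
Since $u_j=G_0(k_j)(f_j-V_ju_j)$, (F1) shows that $u_j$ is bounded in $L^{p'}$ and that $\norm{|V_j|^{1/2}u_j}_{L^2}\gtrsim1$. By \eqref{size}, after a translation, $\norm{|x|^{-1}u_j}_{L^2}\gtrsim1$. The region $|x|>L$ contributes $o(1)$ to this norm as $L\to\infty$, uniformly in $j$, because $|x|^{-1}\in L^{n+1}(|x|>1)$. Hardy's inequality and \eqref{Caccioppoli} now show that $u_j$ is bounded in $\H^1_{\mathrm{loc}}$ and that $\norm{u_j}_{L^2(B(0,2L))}\gtrsim1$ for some fixed $L$.

Along a subsequence, $u_j\to u\ne0$ weakly in $\X$ and $\H^1_{\mathrm{loc}}$, and strongly in $L^b_{\mathrm{loc}}$ for $b<2^*$. We may also assume that $V_j\to V$ weak-$*$ in $L^{n/2,\infty}$ and $\mu_j\to\mu$ vaguely. Both \eqref{positive} and \eqref{size} pass to the limit. Since $2/n+1/2^*<1$, we have $V_ju_j\to Vu$ in distributions, and therefore weakly in $\X'$. For $\psi\in C_0^\infty$, \eqref{free} and dominated convergence give $G_0(k_j)\psi\to G_0(1)\psi$ in $\X$. It follows that $u=-G_0(1)Vu$, which contradicts Lemma \ref{lemma_absence}.
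\end{proof}

\section{Multilinear estimates for the free resolvent}
\label{section_Born}
In this section $k\in I$ and all constants depend only on $n$. A {\it bump} on the ball $Q=B(c,R)$, $R\ge1$, is a function $b\in C_0^{m_0}(Q)$ with $|\partial^\alpha b|\le R^{-2-|\alpha|}$ for $|\alpha|\le m_0$. We fix $N\ge1$, bumps $b_i$ on arbitrary balls $Q_i=B(c_i,R_i)$ for $1\le i\le N$, and points $x\ne y$. Set
$$
\G(k)=[G_0b_NG_0\cdots b_1G_0](x,y),\qquad P=R_1\cdots R_N,\qquad D=|x-y|.
$$
Powers of $N$ will be absorbed in $C^N$ without comment.

\begin{proposition}
\label{proposition_Born}
We have $\norm{e^{-ikD}\G(k)}_{(\<D\>)}\le C^NP^{-1/10}(1+D^{2-n})$.
\end{proposition}

We shall use the Agmon--H\"ormander estimate \cite{AgHo} in a translation invariant form. If $f$ is supported in a ball of radius $R\ge1$, then
\begin{align}
\label{AH}
\norm{G_0(k)f}_*\le CR^{1/2}\norm{f}_{L^2},\qquad\norm{u}_*:=\sup_{a\in\R^n,\ r\ge1}r^{-1/2}\norm{u}_{L^2(B(a,r))}.
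\end{align}
This also holds for complex $k$ near $I$ with $\operatorname{Im}k>0$. The usual proof applies: up to a bounded multiplier, $G_0(k)$ is a finite sum of multipliers supported where some $|\xi_j|\sim1$, and each of these maps $L^1_{x_j}L^2$ to $L^\infty_{x_j}L^2$.

The first lemma bounds $\G$ pointwise. Its proof uses rotation vector fields and Sobolev's inequality on spheres, as in Klainerman's method \cite{Kla}.

\begin{lemma}
\label{lemma_pointwise}
We have $|\G(k)|\le C^NP^{-1}g(D)$.
\end{lemma}

\begin{proof}
With a radial cutoff, write $G_0=G'+G''$, where the convolution kernel $G'$ is integrable and supported in the unit ball, and $G''$ is smooth and $O(\<x\>^{-\gamma})$. Then $\G$ is the kernel of
$$
G'b_N\cdots b_1G'+\sum_{i=0}^N\big(G_0b_N\cdots G_0b_{i+1}G''\big)\big(b_iG'\cdots b_1G'\big).
$$
In the first term one of the $N+1$ steps has length at least $D/(N+1)$, so this term is bounded by $C^NP^{-2}g(D)$. The measure $b_iG'\cdots b_1G'\delta_y$ is supported within distance $N$ of $y$, and its mass is at most $C^i(R_1\cdots R_i)^{-2}$. After a translation, it therefore suffices to estimate
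$$
u_0=G'',\qquad u_i=G_0b_iu_{i-1}.
$$

Let $\Omega^\alpha$ denote a product of $|\alpha|$ of the fields $z_j\partial_l-z_l\partial_j$. These fields commute with $G_0$. Set
$$
L_0=1,\quad L_i=\max(L_{i-1},1+|c_i|/R_i),\quad K_i=C_1^{i+1}(R_1\cdots R_i)^{-1}.
$$
We prove by induction that, if $C_1$ is large,
\begin{align}
\label{induction_1}
\norm{\Omega^\alpha u_i}_*&\le K_iL_i^{|\alpha|-\gamma},&&|\alpha|\le2n+2,\\
\label{induction_2}
|\Omega^\alpha u_i(z)|&\le K_iL_i^{|\alpha|}(L_i+|z|)^{-\gamma},&&|\alpha|\le n.
\end{align}
The case $\alpha=0$ of \eqref{induction_2} proves the lemma. Both bounds hold for the radial function $u_0$. Assume them for $i-1$, and write $K=K_{i-1}$, $L=L_i$, $R=R_i$ and $f=b_iu_{i-1}$.

We have $|\Omega^\alpha b_i|\lesssim R^{-2}L^{|\alpha|}$. Moreover, either $L\le4L_{i-1}$, or $|z|\sim LR$ on $Q_i$. It follows that
$$
\norm{\Omega^\alpha u_{i-1}}_{L^2(Q_i)}\lesssim KR^{1/2}L^{|\alpha|-\gamma},\quad|\alpha|\le2n+2.
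$$
Indeed, we use \eqref{induction_1} if $L\le4L_{i-1}$ or $|\alpha|\ge\gamma$, and \eqref{induction_2} otherwise. Leibniz's rule and \eqref{AH} now give
\begin{align}
\label{induction_3}
\norm{\Omega^\alpha u_i}_*\lesssim KR^{-1}L^{|\alpha|-\gamma},\quad|\alpha|\le2n+2,
\end{align}
which is \eqref{induction_1}.

Let $|\alpha|\le n$ and $v=\Omega^\alpha u_i$. Then $(-\Delta-k^2)v=\Omega^\alpha f$, and the same dichotomy gives
\begin{align}
\label{induction_4}
|\Omega^\alpha f(z)|\lesssim KR^{-2}L^{|\alpha|}(L+|z|)^{-\gamma}\one_{Q_i}(z).
\end{align}
If $|z|\le10L$, then \eqref{induction_2} follows from \eqref{induction_3}, \eqref{induction_4} and the interior estimate
$$
|v(z)|\lesssim\norm{v}_{L^2(B(z,1))}+\norm{\Omega^\alpha f}_{L^\infty(B(z,1))}.
$$

Suppose that $z=r_0\omega$ with $|\omega|=1$ and $r_0>10L$. Put $\ell=r_0/L$ and $J=[r_0,r_0+\ell]$. Apply Sobolev's inequality, with $n$ derivatives, on the spherical cap of radius $1/L$ around $\omega$, and integrate over $r\in J$. The resulting sector lies in $B(z,3\ell)$, so \eqref{induction_3} yields
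\begin{align}
\label{induction_5}
\norm{r^\gamma v(r\omega)}_{L^2(J)}+L^{-2}\norm{r^\gamma\Delta_{S^{n-1}}v(r\omega)}_{L^2(J)}\lesssim\ell^{1/2}KR^{-1}L^{|\alpha|}.
\end{align}
The function $w(r)=r^\gamma v(r\omega)$ solves
$$
-w''-k^2w=r^\gamma\Omega^\alpha f+r^{\gamma-2}\big(\Delta_{S^{n-1}}-\gamma(\gamma-1)\big)v.
$$
Both terms on the right are $O(KR^{-1}L^{|\alpha|})$ in $L^1(J)$. For the first, we use \eqref{induction_4} and the fact that the ray meets $Q_i$ in a segment of length at most $2R$. For the second, we use \eqref{induction_5} and $r_0^{-2}L^2\ell=1/\ell\le1$. Since $\ell\ge1$, variation of constants gives
$$
|w(r_0)|\lesssim\ell^{-1/2}\norm{w}_{L^2(J)}+\norm{w''+k^2w}_{L^1(J)}\lesssim KR^{-1}L^{|\alpha|}.
$$
This proves \eqref{induction_2}.
\end{proof}

We next introduce the quantity which controls the delay. Let $X_i=|c_i-x|/R_i$, $Y_i=|c_i-y|/R_i$ and
\begin{align}
\label{Lambda}
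\Lambda=1+\min_{0\le j\le N}\max\{Y_1,\dots,Y_j,X_{j+1},\dots,X_N\}.
\end{align}
Thus $\Lambda$ is of order one when the chain consists of bumps close to $y$ followed by bumps close to $x$, distances being measured in units of the radii. The following two lemmas show that $\G$ is small when $\Lambda$ is large, and that each derivative of $e^{-ikD}\G$ costs only a factor $\Lambda$.

\begin{lemma}
\label{lemma_gain}
We have $|\G(k)|\le C^NP^{-1}g(D)\min\{1,\ P/\Lambda,\ \<D\>^\gamma\Lambda^{-2\gamma}\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma_pointwise} we may assume $\Lambda\ge3$. We first show that
\begin{align}
\label{cut}
|\G|\le C^NP^{-1}(Y_iX_j)^{-\gamma}\quad\text{if }i\le j\text{ and }Y_i,X_j\ge2.
\end{align}
Let $v_l=G_0b_{l-1}\cdots b_1G_0\delta_y$ be the wave arriving at $b_l$. Lemma \ref{lemma_pointwise}, or \eqref{free} if $i=1$, gives the case $l=i$ of
$$
R_l^{-1/2}\norm{v_l}_{L^2(Q_l)}\le C^l(R_1\cdots R_{l-1})^{-1}Y_i^{-\gamma}.
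$$
By \eqref{AH} this bound extends to $i\le l\le j$. Similarly, the $L^2(Q_j)$ norm of $[G_0b_N\cdots b_{j+1}G_0](x,\cdot)$ is at most $C^N(R_{j+1}\cdots R_N)^{-1}R_j^{1/2}X_j^{-\gamma}$. Cauchy--Schwarz on $Q_j$ proves \eqref{cut}.

Let $i$ be the first index with $Y_i\ge\Lambda-1$. It exists by the choice $j=N$ in \eqref{Lambda}. By the choice $i-1$, there is $j\ge i$ with $X_j\ge\Lambda-1$. Then \eqref{cut} gives $|\G|\le C^NP^{-1}\Lambda^{-2\gamma}$, which implies the third bound.

We claim also that
$$
|\G|\le C^NP^{-1}\<D\>^{-\gamma}(P/\Lambda)^\gamma.
$$
For $D\le10P$ this follows from the preceding bound. Let $D>10P$. If $|c_i-x|\ge D/2$, apply \eqref{cut} to the pair $(i,i)$. Otherwise $|c_i-y|\ge D/2$, and we apply it to $(i,j)$. This proves the claim. Since $\gamma\ge1$, the claim and Lemma \ref{lemma_pointwise} give the second bound.
\end{proof}

\begin{lemma}
\label{lemma_derivative}
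For $j\le m_0$ we have $|\partial_k^j(e^{-ikD}\G(k))|\le C^NP^n\Lambda^jg(D)$.
\end{lemma}

\begin{proof}
Put $z_0=y$, $z_{N+1}=x$ and $w_l=z_{l+1}-z_l$ for $0\le l\le N$. Then
$$
e^{-ikD}\G=\int e^{ik\Theta}a\,dz_1\cdots dz_N,\quad\Theta=\sum_l|w_l|-D\ge0,\quad a=\prod_lA(k,|w_l|)\prod_ib_i(z_i).
$$
Let $\bar a=\prod_lg(|w_l|)\prod_i\one_{Q_i}(z_i)$. One of the $|w_l|$ is at least $D/(N+1)$, and $\int_{Q_i}g(|z-z'|)\,dz\lesssim R_i^n$ for all $z'$. Hence $\int\bar a\le C^NP^ng(D)$. It is thus enough to prove
\begin{align}
\label{moment}
\Big|\int e^{ik\Theta}\Theta^j\partial_k^{j'}a\,dz\Big|\le C^N\Lambda^j\int\bar a\,dz,\quad j+j'\le m_0.
\end{align}

{\it Step 1: choice of a long step}. Let $j_0$ attain the minimum in \eqref{Lambda}. Call an index $i$ {\it small} if $R_i<D/(10\Lambda)$. For all other indices, both $X_i$ and $Y_i$ are at most $11\Lambda$. Let $l_-$ be the last small index $\le j_0$, or $0$ if there is none. Let $l_+$ be the first small index $>j_0$, or $N+1$ if there is none. For every $l$ with $l_-\le l<l_+$ we then have
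\begin{align}
\label{sides}
Y_i\le11\Lambda\quad(i\le l),\qquad X_i\le11\Lambda\quad(i>l).
\end{align}
On the support of $a$, both $|z_{l_-}-y|$ and $|z_{l_+}-x|$ are at most $D/10$. Therefore $\sum_{l_-\le l<l_+}|w_l|\ge D/2$.

Choose $\chi\in C_0^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and set
$$
\chi_l=\chi\big(8(N+1)|w_l|/D\big),\qquad\zeta_l=(1-\chi_l)\prod_{l_-\le l'<l}\chi_{l'}.
$$
The functions $\zeta_l$, $l_-\le l<l_+$, sum to $1$ on the support of $a$. We fix $l$ and replace $\partial_k^{j'}a$ by $B=\zeta_l\partial_k^{j'}a$. On its support, $D\le8(N+1)|w_l|$.

{\it Step 2: integration by parts}. We dilate the first $l$ points about $y$ and the remaining ones about $x$. The generator is
$$
Z=\sum_{1\le i\le l}(z_i-y)\cdot\nabla_{z_i}+\sum_{l<i\le N}(z_i-x)\cdot\nabla_{z_i}.
$$
It satisfies $Zw_{l'}=w_{l'}$ for $l'\ne l$, and $Zw_l=w_l-(x-y)$. By \eqref{free} and \eqref{sides},
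\begin{align}
\label{amplitude}
|Z^mB|\le C^N\Lambda^m\bar a,\quad m\le m_0.
\end{align}
With $\omega=w_l/|w_l|$ and $\beta=D-\omega\cdot(x-y)\ge0$, a direct computation gives
$$
\Psi:=Z\Theta=\Theta+\beta,\qquad Z\beta=\beta\,\frac{D+\omega\cdot(x-y)}{|w_l|}.
$$
On the support of $B$, the last fraction and its $Z$-derivatives are bounded by powers of $N+1$. Hence $|Z^m\beta|\le C^N\beta$ and $|Z^m\Theta|+|Z^m\Psi|\le C^N\Psi$ for $m\le m_0$. In particular, $|Z^m(\Theta/\Psi)|\le C^N$.

Since $Ze^{ik\Theta}=ik\Psi e^{ik\Theta}$ and $\operatorname{div}Z=nN$, we obtain for $j\ge1$
$$
\int e^{ik\Theta}\Theta^jB\,dz=\frac ik\int e^{ik\Theta}\Theta^{j-1}\Big[(j-1)B+(Z+nN)\Big(\frac\Theta\Psi B\Big)\Big]dz.
$$
To justify this, note that $Z$ is the radial field in $\R^{nN}$ centred at $(y,\dots,y,x,\dots,x)$. Along almost every ray from this centre, $\Theta>0$ and $w_{l'}\ne0$ for $l'\ne l$, so we may integrate by parts on the ray. All integrands are in $L^1$, so there is no boundary term at the centre.

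The expression in brackets satisfies \eqref{amplitude} with one derivative fewer and one more factor $\Lambda$. Repeating the step $j$ times proves \eqref{moment}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition_Born}]
Let $m(k)=e^{-ikD}\G(k)/g(D)$. For $s\le n$, put $\ep=s/m_0\le1/(50n)$. Interpolation between $C^0$ and $C^{m_0}$ and Lemma \ref{lemma_derivative} give
$$
\norm{m}_{C^s}\le C^NP^{n\ep}\Lambda^s\norm{m}_{C^0}^{1-\ep}.
$$
For $s=3/4$ we use Lemma \ref{lemma_gain} in the form $\norm{m}_{C^0}\le C^NP^{-1/8}\Lambda^{-7/8}$. This gives $\norm{m}_{C^{3/4}}\le C^NP^{-1/10}$. For $s=\gamma+3/4$ we use $\norm{m}_{C^0}\le C^NP^{-1}\<D\>^\gamma\Lambda^{-2\gamma}$. Since $\gamma\ge1$, we have $2\gamma(1-\ep)\ge s$, and so $\norm{m}_{C^{\gamma+3/4}}\le C^NP^{-1/10}\<D\>^\gamma$. The assertion follows because $\<D\>^\gamma g(D)\sim1+D^{2-n}$.
\end{proof}

\section{An abstract inversion method}
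\label{section_abstract}
We consider matrices $F=(F_{\bi\bj}(k))$, indexed by a subset of $\Z^n$, whose entries are functions on $I$ with values in bounded operators between Banach spaces. Set
$$
[F_{\bi\bj}]=\big\|e^{-ik|\bi-\bj|}F_{\bi\bj}(k)\big\|_{(\<\bi-\bj\>)},\qquad\norm{F}_\K=\sup_{\bi,\bj}[F_{\bi\bj}].
$$

\begin{lemma}
\label{lemma_product}
Regard $F_{\bi\bl}F'_{\bl\bj}$ as an entry with indices $(\bi,\bj)$. Then
$$
[F_{\bi\bl}F'_{\bl\bj}]\le C\min(\<\bi-\bl\>,\<\bl-\bj\>)^{-1/4}[F_{\bi\bl}][F'_{\bl\bj}].
$$
Consequently, if $W=(W_\bl)$ is diagonal and independent of $k$, then
\begin{align}
\label{product}
\norm{FWF'}_\K\le C\norm{F}_\K\norm{F'}_\K\sup_\bi\sum_\bl\<\bi-\bl\>^{-1/4}\norm{W_\bl}.
\end{align}
\end{lemma}

\begin{proof}
Normalize both entries to have norm one. Let $X$ and $Y$ be the larger and the smaller of $\<\bi-\bl\>$ and $\<\bl-\bj\>$. After removal of the phase $e^{ik|\bi-\bj|}$, the product is $m=e^{ik\theta}m_1m_2$. Here $m_1,m_2$ are the amplitudes of the two entries, and $0\le\theta\le2Y$. The $C^s$ norm of a product is bounded by a sum of terms in which one factor is measured in $C^s$ and the others in $C^0$. Since $\gamma\ge1$, we get
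\begin{align*}
\norm{m}_{C^{3/4}}&\lesssim Y^{3/4}(XY)^{-\gamma}\le X^{-\gamma}Y^{-1/4},\\
\norm{m}_{C^{\gamma+3/4}}&\lesssim Y^{\gamma+3/4}(XY)^{-\gamma}+X^{-\gamma}+Y^{-\gamma}\lesssim Y^{-1/4}.
\end{align*}
As $\<\bi-\bj\>\le2X$, the first assertion follows. Summation over $\bl$ gives \eqref{product}.
\end{proof}

\begin{lemma}
\label{lemma_inverse}
Let $F$ be indexed by a set with at most $J$ elements. Suppose that $\norm{F}_\K\le K$, and that $F(k)$ is invertible with $\norm{F(k)^{-1}}\le K$ for every $k\in I$. Then $\norm{F^{-1}}_\K\le C(n,J,K)$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such matrices $F_j$ with $\norm{F_j^{-1}}_\K\to\infty$. After labelling the indices and passing to a subsequence, each mutual distance either stays bounded or tends to infinity. This divides the indices into clusters. Write $F_j=D_j+O_j$, where $D_j$ contains the entries within clusters and $O_j$ those between different clusters.

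We have $\sup_k\norm{O_j(k)}\to0$. Hence, for large $j$, $D_j(k)^{-1}$ exists and is uniformly bounded, and it has entries only within clusters. For such matrices the $\K$ norm is equivalent to the $C^{\gamma+3/4}$ norm. Differentiating the inverse, we see that $\norm{D_j^{-1}}_\K$ is bounded.

By Lemma \ref{lemma_product}, $B_j=D_j^{-1}O_j$ is bounded in $\K$. It has entries only between different clusters, so the same lemma gives $\norm{B_j^2}_\K\to0$. Therefore
$$
F_j^{-1}=(1-B_j^2)^{-1}(1-B_j)D_j^{-1}
$$
is bounded in $\K$, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{theorem_1}, \ref{theorem_2} and \ref{theorem_3}}
\label{section_proof}
We identify an operator $F$ with the matrix of its blocks $\one_\bi F\one_\bj$. Constants may now depend on $M$ and $\delta$.

\begin{proof}[Proof of Theorem \ref{theorem_3}]
Write $V=V^s+V^c$ with $V^s=\sum_{R\ge R_0}V_R$, where the large dyadic number $R_0=R_0(n,M)$ is chosen below.

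{\it Step 1: the smooth part}. By \eqref{atoms} and a partition of unity at each scale, $V^s=\sum_Q\theta_Qb_Q$. Here $b_Q$ is a bump on a ball $Q$ of dyadic radius $R_Q\ge R_0$, $\theta_Q\ge0$, and $\sum_{R_Q=R}\theta_Q\le C_nM$ for each $R$. In particular,
$$
\sum_Q\theta_QR_Q^{-1/10}\le C_nMR_0^{-1/10}.
$$
Define $G^s=\sum_{N\ge0}(-G_0V^s)^NG_0$. If $R_0$ is large, then Proposition \ref{proposition_Born} and \eqref{free} give
$$
\big\|e^{-ik|x-y|}G^s(k;x,y)\big\|_{(\<x-y\>)}\lesssim1+|x-y|^{2-n}.
$$
On $\square_\bi\times\square_\bj$ we have $|x-y|=|\bi-\bj|+O(1)$, and the kernel on the right maps $\X'$ to $\X$. Thus $\norm{G^s}_\K\lesssim1$.

We also need $G^s$ for complex $k$ near $I$ with $\operatorname{Im}k\ge0$. Enlarging $R_0$, we get $\norm{G_0V^su}_*\le\frac12\norm{u}_*$ from \eqref{AH}. By \eqref{free}, $\norm{G_0\one_\bj f}_*\lesssim\norm{f}_{\X'}$, and by duality $\norm{\one_\bi G_0b_Qu}_\X\lesssim R_Q^{-1}\norm{u}_*$. Hence the expansion of $G^s_{\bi\bj}(k)$ into chains of bumps converges absolutely and uniformly in $k$. These blocks are therefore uniformly bounded, and each is norm continuous in $k$ up to the real axis.

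{\it Step 2: light and heavy cubes}. By \eqref{atoms},
$$
|V^c(x)|\le2\int_{|x-a|\le R_0}|x-a|^{-2}\,d\mu(a).
$$
By Minkowski's inequality, the numbers $v_\bl=\norm{\one_\bl V^c}_{L^{n/2,\infty}}$ satisfy $\sum_\bl v_\bl\le M':=C_nR_0^nM$. Given $\eta>0$, let $S=\{\bl:v_\bl\ge\eta\}$. This set has at most $M'/\eta$ elements. Write $V^c=V^\flat+V^\sharp$, where $V^\sharp=\sum_{\bl\in S}\one_\bl V^c$. For every $L\ge1$,
$$
\sup_\bi\sum_{\bl\notin S}\<\bi-\bl\>^{-1/4}v_\bl\le C_n\eta L^n+M'L^{-1/4}.
$$
We make this small by choosing first $L$ and then $\eta$, in terms of $n$ and $M$ only. Then $G^sV^\flat$, $k\in I$, is a contraction for the norm $\sup_\bi\norm{\one_\bi u}_\X$. By \eqref{product}, the matrix
$$
G^\flat=\sum_{N\ge0}(-G^sV^\flat)^NG^s
$$
satisfies $\norm{G^\flat}_\K\lesssim1$. It is symmetric for the bilinear pairing $(f,u)=\int fu$.

{\it Step 3: boundary values}. Let $f\in\X'$ have compact support. For $\kappa$ near $I$ with $\operatorname{Im}\kappa>0$, the function $u_\kappa=(H-\kappa^2)^{-1}f\in\H^1$ satisfies
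$$
(1+G_0(\kappa)V^s)u_\kappa=G_0(\kappa)(f-V^cu_\kappa).
$$
By Step 1, $u_\kappa=G^s(\kappa)(f-V^cu_\kappa)$. By Proposition \ref{proposition_uniform}, $u_\kappa$ stays bounded in $\X$ as $\kappa\to k\in I$. Let $u$ be any weak limit point. Since $\sum v_\bl<\infty$, Step 1 and dominated convergence give $u=G^s(k)(f-V^cu)$. Hence, by Step 2,
\begin{align}
\label{limit}
u=G^\flat(k)(f-V^\sharp u),\qquad\norm{u}_\X\lesssim\norm{f}_{\X'}.
\end{align}

Let $F(k)=1+G^\flat(k)V^\sharp$, restricted to the cubes of $S$. Given $w\in\X$ on these cubes, apply \eqref{limit} with $f=V^\sharp w$. We find that $F(k)(w-u)=w$ there. Thus $F(k)$ is surjective, with uniformly bounded preimages. It is also injective. Indeed, if $F(k)w_0=0$, then the symmetry of $G^\flat$ gives
$$
(V^\sharp w_0,F(k)w)=(V^\sharp F(k)w_0,w)=0
$$
for all $w$. By surjectivity $V^\sharp w_0=0$, and so $w_0=0$.

Lemma \ref{lemma_inverse} now gives $\norm{F^{-1}}_\K\lesssim1$. Moreover, \eqref{limit} determines $u$ uniquely. By density, the weak limit $G(k)$ exists on all of $\X'$, and
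$$
G=G^\flat-G^\flat V^\sharp F^{-1}G^\flat.
$$
Since $S$ has boundedly many elements, Lemma \ref{lemma_product} yields $\norm{G}_\K\lesssim1$.
\end{proof}

To pass to the time-dependent problem we need van der Corput's lemma with a H\"older continuous amplitude.

\begin{lemma}
\label{lemma_oscillatory}
Let $D\ge0$, $\norm{m}_{(\<D\>)}\le1$ and $\psi\in C_0^\infty((1/2,2))$. Then, for $t\in\R$,
\begin{align}
\label{oscillatory_1}
\Big\|\int e^{-itk^2+iDk}\psi m\,dk\Big\|&\lesssim\<t\>^{-\frac n2-\frac14}+\<t\>^{-\frac n2}\one_{\{|t|/2\le D\le8|t|\}},\\
\label{oscillatory_2}
\Big\|\int e^{-itk+iDk}\psi m\,dk\Big\|&\lesssim\<t\>^{-\gamma}.
\end{align}
\end{lemma}

\begin{proof}
We may assume $|t|\ge1$. The Fourier transform of a function $a\in C^s$ with fixed compact support is $O(\<\omega\>^{-s}\norm{a}_{C^s})$. By a change of variables, the same bound holds for $\int e^{i\omega\phi}a$ if $|\phi'|\gtrsim1$ and the derivatives of $\phi$ are bounded.

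If $D\notin[|t|/2,8|t|]$, we apply this with $\omega=|t|+D$ and $s=\gamma+3/4=n/2+1/4$. Otherwise the phase has its critical point at $k_0=D/2t$, with $|k_0|\le4$, and $\norm{m}_{C^{3/4}}\lesssim|t|^{-\gamma}$. Use a smooth dyadic partition around $k_0$. The part $|k-k_0|\lesssim|t|^{-1/2}$ contributes $O(|t|^{-\gamma-1/2})$. We rescale the part $|k-k_0|\sim2^j|t|^{-1/2}$ to unit length and apply the bound above with $\omega=4^j$ and $s=3/4$. Its contribution is $O(2^{-j/2}|t|^{-\gamma-1/2})$. Summing over $j\ge0$ proves \eqref{oscillatory_1}.

Finally, the integral in \eqref{oscillatory_2} is both $O(\<D\>^{-\gamma})$ and $O(\<t-D\>^{-\gamma})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_1}]
{\it Step 1: estimates at a fixed frequency}. Assume (H$_q$) for some $2\le q\le\infty$. This hypothesis is invariant under scaling. For a bounded real Lipschitz function $\xi$ and $u\in\H^1$, the positivity of $H$ gives
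$$
\operatorname{Re}\<Hu,e^{2\xi}u\>\ge-\norm{\nabla\xi}_{L^\infty}^2\norm{e^\xi u}_{L^2}^2.
$$
This implies the Davies--Gaffney estimate
$$
\norm{\one_Ee^{-tH}\one_{E'}}_{L^2\to L^2}\le e^{-\operatorname{dist}(E,E')^2/4t},
$$
which is equivalent to unit propagation speed for $\cos(t\sqrt H)$; see \cite{CoSi}.

Choose an even real function $\Phi$ with $\hat\Phi\in C_0^\infty((-1,1))$ and $\Phi>0$ on $I$. The kernel of $\Phi(\sqrt H)$ is supported in $|x-y|\le1$. By (H$_q$) and the $TT^*$ argument, $\norm{e^{-tH}}_{L^2\to L^q}\lesssim t^{-\frac n2(\frac12-\frac1q)}$. Integrating against $t^{n-1}e^{-t}$, we see that $(1+H)^{-n}$ maps $L^2$ to $L^q$, and hence so does $\Phi(\sqrt H)$. By the support property,
\begin{align}
\label{Bernstein}
\Phi(\sqrt H):\ell^qL^2\to L^q,\qquad\Phi(\sqrt H):L^{q'}\to\ell^{q'}L^2,
\end{align}
where the sequence norms are taken over the unit cubes.

Let $\varphi\in C_0^\infty((1/2,2))$, $U_\lambda(t)=e^{-itH}\varphi(\sqrt H/\lambda)$ and $\psi=\varphi/\Phi^2$. Then $U_1(t)=\Phi(\sqrt H)T(t)\Phi(\sqrt H)$ with $T(t)=e^{-itH}\psi(\sqrt H)$. Stone's formula and Proposition \ref{proposition_uniform} give
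$$
\one_\bi T(t)\one_\bj=\frac1{\pi i}\int e^{-itk^2}\psi(k)\,\one_\bi\big(G(k)-G(k)^*\big)\one_\bj\,k\,dk.
$$
By Theorem \ref{theorem_3}, the $L^2$ operator norm of this block is bounded by the right side of \eqref{oscillatory_1} with $D=|\bi-\bj|$. In particular, $\norm{T(t)}_{\ell^1L^2\to\ell^\infty L^2}\lesssim|t|^{-n/2}$. We interpolate with the $L^2$ bound, use \eqref{Bernstein} and rescale. The result is
\begin{align}
\label{localized}
\sup_{\lambda>0}\norm{U_\lambda(t)}_{L^{q'}\to L^q}\lesssim|t|^{-n(\frac12-\frac1q)}.
\end{align}
The same argument with \eqref{oscillatory_2} proves assertion (3).

{\it Step 2: summation for $q=\infty$}. Choose $\varphi$ so that $\sum_{\lambda\in2^\Z}\varphi(k/\lambda)=1$ for $k>0$. By \eqref{positive}, $H$ has no kernel, so $e^{-itH}=\sum_\lambda U_\lambda(t)$ strongly.

Under (H$_\infty$), the kernel of $U_1(t)$ at $(x,y)$ is bounded by a constant times the largest norm of a block $\one_\bi T(t)\one_\bj$ with $|\bi-x|+|\bj-y|\le C_n$. After rescaling, \eqref{oscillatory_1} therefore gives
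$$
|U_\lambda(t;x,y)|\lesssim\lambda^n\<\lambda^2t\>^{-\frac n2-\frac14}+|t|^{-\frac n2}\one_{\{\lambda|t|/4\le|x-y|\le16\lambda|t|\}}.
$$
The first terms sum to $O(|t|^{-n/2})$. For fixed $t,x,y$, the second term is nonzero for at most seven values of $\lambda$. This proves (D$_\infty$). If $V\ge0$, the heat kernel of $H$ is dominated by the free one, so (H$_\infty$) holds.

{\it Step 3: summation for $q<q_0$}. Assume (H$_{q_0}$) and let $2\le q<r<q_0$. Interpolation with the Davies--Gaffney estimate gives (H$_q$), and also
$$
\norm{\one_Ee^{-tH}\one_{E'}}_{L^{r'}\to L^r}\lesssim t^{-n(\frac12-\frac1r)}e^{-c\operatorname{dist}(E,E')^2/t}.
$$
Under this bound, Blunck's multiplier theorem \cite{Blu} shows that $m(H)$ is bounded on $L^{q'}$, uniformly over functions satisfying $|s^jm^{(j)}(s)|\le1$ for $j\le n+1$. Let $\tilde\varphi\in C_0^\infty((0,\infty))$ be real and equal to $1$ on $I$, and set $f_\lambda=\tilde\varphi(\sqrt H/\lambda)f$. The inequalities of Khinchin and Minkowski give
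$$
\sum_\lambda\norm{f_\lambda}_{L^{q'}}^2\lesssim\norm{f}_{L^{q'}}^2.
$$
Since $\<e^{-itH}f,f'\>=\sum_\lambda\<U_\lambda(t)f_\lambda,f'_\lambda\>$, (D$_q$) follows from \eqref{localized} and Cauchy--Schwarz.

{\it Step 4: the converse}. Assume (D$_q$) for some $2\le q\le\infty$, and let $f,f'\in L^2\cap L^{q'}$. The function $z^{n(1/2-1/q)}\<e^{-zH}f,f'\>$ is holomorphic for $\operatorname{Re}z>0$, continuous up to the boundary and of polynomial growth. On the imaginary axis it is bounded by $C\norm{f}_{L^{q'}}\norm{f'}_{L^{q'}}$. By the Phragm\'en--Lindel\"of theorem the same bound holds for $z>0$, which is (H$_q$).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_2}]
By Hardy's inequality, Assumption \ref{assumption_A} holds with $\mu=C_n|\nu|$ and $\delta=1-4c/(n-2)^2$. If $c=0$, we apply Theorem \ref{theorem_1}\,(1) and interpolate.

Let $c>0$, and let $p_t(x,y)$ be the heat kernel of $-\Delta-c|x|^{-2}$. By \cite{LiSo,MiSe}, it is bounded above and below by expressions of the form
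$$
C_1t^{-n/2}\Big(1+\frac{\sqrt t}{|x|}\Big)^{\sigma(c)}\Big(1+\frac{\sqrt t}{|y|}\Big)^{\sigma(c)}e^{-C_2|x-y|^2/t}.
$$
Thus this operator satisfies (H$_q$) exactly when $q<n/\sigma(c)$. Let $\nu_-$ be the negative part of $\nu$. The Feynman--Kac formula and Jensen's inequality give
$$
0\le e^{-tH}(x,y)\le\frac1c\int p_t(x-a,y-a)\,d\nu_-(a).
$$
Hence $H$ satisfies (H$_{q_0}$) for all $q_0<n/\sigma(c)$, with a constant depending only on $n$, $c$ and $q_0$. Both the estimate and its optimality now follow from Theorem \ref{theorem_1}\,(2).
\end{proof}

\end{document}
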